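\documentclass[10pt,twoside]{amsart}
\usepackage{amssymb}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{defn}[theorem]{Definition}
\newtheorem*{notation}{Notation}
\newtheorem{example}[theorem]{Example}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{question}[theorem]{Question}

\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\RR}{\mathbb{R}}
\DeclareMathOperator{\Cay}{Cay}

\begin{document}

\title{Circulant digraphs and Hamiltonian cycles}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We show that one can decide in polynomial time whether a circulant digraph has a Hamiltonian cycle, even when its order and its connection set are written in binary. This solves a problem left open by Yang, Burkard, \c{C}ela and Woeginger. The proof rests on the cycle structure of the permutations that occur in a three-lines circulant determinant.
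\end{abstract}

\maketitle

\section{Introduction}

Circulant digraphs are studied as Cayley digraphs of cyclic groups, as interconnection networks, and as a special case of the travelling salesman problem. An undirected circulant graph on at least three vertices is Hamiltonian as soon as it is connected (see \cite{BS}). For digraphs this is false, and finding the Hamiltonian ones is an old problem.

For $S\subset\ZZ_n\setminus\{0\}$, let $\Cay(\ZZ_n;S)$ be the digraph on $\ZZ_n$ with the arcs $x\to x+s$, $s\in S$. It is connected exactly when $S$ generates $\ZZ_n$. We ask for which $n$ and $S$ it has a directed Hamiltonian cycle, and how hard this is to decide.

For $|S|=2$ an arithmetic criterion was found by Rankin \cite{R}. Yang, Burkard, \c{C}ela and Woeginger \cite{YBCW} gave a polynomial-time test in this case, and left the complexity of the general problem open. For $|S|\ge3$ only special families have been treated. Curran and Witte \cite{CW} handled those that resemble products of directed cycles, and conjectured that a minimal generating set with at least three elements always gives a Hamiltonian digraph. Locke and Witte \cite{LW} found two infinite families of non-Hamiltonian examples with $|S|=3$, all of even order, and asked whether there are others. Morris, Morris and Webb \cite{MMW} settled the sets $\{2,3,c\}$. For recent work on Hamiltonian paths in abelian Cayley digraphs, see \cite{DMM,P}.

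Our main result is Theorem \ref{thm:P}: \emph{whether $\Cay(\ZZ_n;S)$ is Hamiltonian can be decided in time polynomial in $|S|$ and $\log n$.} It follows from a structure theorem (Theorem \ref{thm:general}). If a generating set $S$ has at least three elements, and two of them satisfy no relation with small coefficients, then the digraph is Hamiltonian or belongs to one of the families of Locke and Witte. In particular:
\begin{itemize}
\item every connected circulant digraph of sufficiently large outdegree is Hamiltonian;
\item outside that family, the number of connected non-Hamiltonian circulant digraphs of order $n$ and outdegree at least three is bounded independently of $n$, up to isomorphism.
\end{itemize}

Our starting point is an idea of De Poi, Mezzetti, Micha{\l}ek, Mir\'o-Roig and Nevo \cite{DMMMN}, who extended work of Loehr, Warrington and Wilf \cite{LWW}. They consider the permutations of $\ZZ_n$ that move $A$ points by $a$, move $B$ points by $b$, and fix the rest, where $\gcd(a,b,n)=1$. They show that all nontrivial cycles of such a permutation have the same step counts, and that there are $\gcd(A,B,(aA+bB)/n)$ of them. After a translation, every cycle cover of a circulant digraph of outdegree three is a permutation of this kind. We use this rigidity to control the sign of a cover, to arrange local switches along parallel cycles, and to recognize Hamiltonian cycles from their step counts. The topological form of the rigidity, and the use of primitive lattice points for Hamiltonicity, go back to \cite{CW}. Switching three arcs at a time, and the resulting parity obstruction, appear in \cite{LW}.

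Section \ref{sec:three} treats connection sets with three elements. We state the result (Theorem \ref{thm:three}), show by examples that its hypotheses are needed, and prove it after a series of lemmas on permutations. Section \ref{sec:general} passes to arbitrary connection sets. One step there is a proof of the conjecture of Curran and Witte for cyclic groups. Section \ref{sec:complexity} gives the algorithm.

\begin{notation}
Throughout, $G=\ZZ_n$, and $\tau_g$ is the translation by $g$. We call $g\in G$ \emph{odd} if $\gcd(g,n)$ is odd, that is, if $\tau_g$ has an odd number of cycles, and \emph{even} otherwise. For even $n$ this is the usual parity. Every generating set contains an odd element. A \emph{character} is a homomorphism to $\RR/\ZZ$. Permutations are composed from right to left, and fixed points count as cycles.
\end{notation}

\section{Three-lines circulant digraphs}\label{sec:three}

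\begin{defn}
A \emph{cover} of $\Cay(G;S)$ is a permutation $\sigma$ of $G$ with $\sigma(x)-x\in S$ for all $x$. We say that $x$ \emph{travels by} $\sigma(x)-x$. Two elements $s,s'\in G$ are \emph{$R$-independent} if $ps+qs'\ne0$ for all integer pairs $(p,q)\neq(0,0)$ with $|p|,|q|\le R$.
\end{defn}

A Hamiltonian cycle is a cover with one cycle. We shall use two known criteria.

\begin{theorem}[{\cite{R}; \cite[Theorems 1.2 and 4.6]{LW}}]\label{thm:known}
Assume that the digraphs below are connected.
\begin{itemize}
\item[(1)] $\Cay(\ZZ_n;a,b)$ is Hamiltonian if and only if there are integers $i,j\ge0$ with $i+j=\gcd(ia+jb,n)=\gcd(a-b,n)$.
\item[(2)] $\Cay(\ZZ_{2k};a,b,b+k)$ is not Hamiltonian if and only if $\gcd(a-b,k)=1$, $\gcd(a,2k)\ne1$, $\gcd(b,k)\neq1$, and either the integer $a$ is even and $k$ is odd, or $a$ is odd and $b,k$ are even.
\end{itemize}
\end{theorem}

\begin{question}
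Apart from the digraphs in (2), can a connected circulant digraph of outdegree three be non-Hamiltonian without having short relations among its generators?
\end{question}

The answer is no, in the following strong form.

\begin{theorem}\label{thm:three}
There is an integer $R_0\ge2$ with the following property. Let $a,b,c$ be distinct nonzero elements that generate $G$. If two of them are $R_0$-independent, and no two differ by an element of order $2$, then $\Cay(G;a,b,c)$ is Hamiltonian.
\end{theorem}

\begin{example}
Let $p,q>2R_0$ be distinct primes. By Theorem \ref{thm:known}, neither $\Cay(\ZZ_{pq};p,q)$ nor $\Cay(\ZZ_{2pq};2p,q,q+pq)$ is Hamiltonian, although both have an $R_0$-independent pair of generators. The digraphs $\Cay(\ZZ_{12k};6k,6k+2,6k+3)$ are not Hamiltonian either \cite[Theorem 3.1]{LW}. So the independence hypothesis cannot be dropped.
\end{example}

\subsection{Notation}
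Let $\chi$ be a character of $G$ whose values at $a,b,c$ are represented by real numbers $\alpha<\beta<\gamma<\alpha+1$. Put
\[
\sigma_\chi(x)=\begin{cases}
x+c&\text{if }\chi(x)\in[\alpha,\beta),\\
x+a&\text{if }\chi(x)\in[\beta,\gamma),\\
x+b&\text{if }\chi(x)\in[\gamma,\alpha+1).
\end{cases}
\]
The image arcs $[\alpha+\beta,\alpha+\gamma)$, $[\alpha+\gamma,\beta+\gamma)$ and $[\beta+\gamma,\alpha+\beta+1)$ partition the circle, so $\sigma_\chi$ is a cover. The endpoints of all these arcs are values of $\chi$. Hence the numbers of vertices that travel by $a,b,c$ are
\begin{equation}\label{eq:counts}
A=n(\gamma-\beta),\qquad B=n(1+\alpha-\gamma),\qquad C=n(\beta-\alpha).
\end{equation}
The cover does not change if we add one integer to all of $\alpha,\beta,\gamma$, or if we replace $(a,b,c;\alpha,\beta,\gamma)$ by $(b,c,a;\beta,\gamma,\alpha+1)$. We write $\sigma_\chi=\tau_b\pi$. The permutation $\pi$ exchanges the preimages of the adjacent arcs $[\alpha,\beta)$ and $[\beta,\gamma)$, and fixes all other points.

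\subsection{Structure of permutations}

\begin{lemma}\label{lem:sign}
The cover $\sigma_\chi$ has an odd number of cycles in each of the following cases:
\begin{itemize}
\item[(1)] $b$ is odd, and $\chi=2\psi$ for a character $\psi$ with values $\alpha/2,\beta/2,\gamma/2$ at $a,b,c$;
\item[(2)] $n$ is even, $\chi(n/2)\ne0$, and at least two of $a,b,c$ are odd.
\end{itemize}
\end{lemma}

\begin{proof}
(1) The support of $\pi$ is the union of $\psi^{-1}(I)$ and $\psi^{-1}(I+\frac12)$, where $I=[\alpha/2,\gamma/2)$, and $\pi$ preserves both sets. Choose $g$ so that $\psi(g)$ is the least value of $\psi$ in $[\frac12,1]$. Since $\alpha/2,\beta/2,\gamma/2$ are values of $\psi$, the translation $\tau_g$ conjugates the first restriction of $\pi$ to the second. So $\pi$ is an even permutation, and $\sigma_\chi$ has the sign of $\tau_b$.

(2) The kernel of $\chi$ has odd order, and $\sigma_\chi$ commutes with the translations by it. So every cycle of the induced permutation of $\chi(G)\cong\ZZ_N$ lifts to an odd number of cycles. Here $N$ is even, and $N\alpha,N\beta,N\gamma$ have the parities of $a,b,c$. The induced permutation is a rotation composed with an exchange of two adjacent blocks. Its sign is
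\[
(-1)^{b+(b-a)(c-b)}=(-1)^{ab+bc+ca}=-1 .
\]
As $N$ is even, it has an odd number of cycles.
\end{proof}

We now describe how to merge cycles. A \emph{switch} of a cover $\sigma$ is a $3$-cycle $\theta$ such that $\sigma\theta$ is a cover. Fix switches $\theta_y$, $y\in J$, with pairwise disjoint supports $Z_y$. Any set of them can be applied simultaneously. For $I\subset J$ let $P_I=\bigcup_{y\in I}Z_y$. Assume that every cycle of $\sigma$ meets $P_J$, and let $\rho$ be the first-return map of $\sigma$ on $P_J$. A \emph{link} from $I$ to $I'$ is a point $x\in P_I$ with $\rho(x)\in P_{I'}$.

Call a permutation $\rho'$ of $P_I$ a \emph{closure} of $I$ if it has an odd number of cycles and $\rho'(x)=\rho(x)$ whenever $x,\rho(x)\in P_I$. Call $I$ \emph{flexible} if for every closure $\rho'$ there is a product $\theta$ of some of the $\theta_y$, $y\in I$, such that $\rho'\theta$ has one cycle.

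\begin{lemma}\label{lem:merge}\leavevmode
\begin{itemize}
\item[(1)] Every one-element subset of $J$ is flexible.
\item[(2)] If $I_1,I_2$ are disjoint and flexible, and there are at least two links from $I_1$ to $I_2$, then $I_1\cup I_2$ is flexible.
\item[(3)] If $J$ is flexible and $\sigma$ has an odd number of cycles, then the digraph is Hamiltonian.
\end{itemize}
\end{lemma}

\begin{proof}
(1) A closure of $\{y\}$ is a $3$-cycle or the identity. In the second case apply $\theta_y$.

(2) Write $P_i=P_{I_i}$, and let $\rho'$ be a closure of $I_1\cup I_2$. It maps at least two points of $P_1$ into $P_2$. Hence $E=\{x\in P_2\mid\rho'(x)\in P_1\}$ has at least two elements, and the restriction of $\rho'$ to $P_2\setminus E$ extends to a permutation of $P_2$ of either sign. One such extension $\rho_2$ is a closure of $I_2$. Choose a product $\theta''$ of switches of $I_2$ such that $\rho_2\theta''$ has one cycle.

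A cycle of $\rho'\theta''$ contained in $P_2$ would be a cycle of $\rho_2\theta''$ that misses $(\theta'')^{-1}(E)$, which is impossible. So all cycles of $\rho'\theta''$ meet $P_1$. Their number is odd, because $\theta''$ is an even permutation. The first-return map $\rho_1$ of $\rho'\theta''$ on $P_1$ is therefore a closure of $I_1$. Choose a product $\theta'$ of switches of $I_1$ such that $\rho_1\theta'$ has one cycle. All cycles of $\rho'\theta''\theta'$ meet $P_1$, and its first-return map there is $\rho_1\theta'$. So it has one cycle.

(3) The map $\rho$ is a closure of $J$, and $\sigma\theta$ has as many cycles as $\rho\theta$.
\end{proof}

Call a real triple $(\alpha,\beta,\gamma)$ \emph{admissible} if, with $\delta=\beta-\alpha$,
\[
\alpha<0<\beta,\qquad \tfrac12<\beta/|\alpha|<2,\qquad \beta+\delta<\gamma<1+\alpha-\delta .
\]

\begin{proposition}\label{prop:band}
Let $a,b,c$ generate $G$, with $a+b\ne0$. Suppose that the values of a character $\chi$ at $a,b,c$ are represented by an admissible triple, and that $\sigma_\chi$ has an odd number of cycles. Then $\Cay(G;a,b,c)$ is Hamiltonian.
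\end{proposition}

\begin{proof}
Let $\sigma=\sigma_\chi$ and $J=\chi^{-1}[0,\delta)$. For $y\in J$ the points $y+a$, $y+b$, $y+c$ lie over the disjoint arcs $[\alpha,\beta)$, $[\beta,\beta+\delta)$, $[\gamma,\gamma+\delta)$. They travel by $c$, $a$, $b$ respectively. So the $3$-cycles $\theta_y=(y+a\ \ y+b\ \ y+c)$ are switches with disjoint supports, and
\[
\sigma(Z_y)=\{y+a+b,\ y+a+c,\ y+b+c\}.
\]
A vertex over $[\beta+\delta,\gamma)$ moves down by steps $|\alpha|<\delta$ until it is over $[\beta,\beta+\delta)$. A vertex over $[\gamma+\delta,1+\alpha)$ moves up by steps $\beta<\delta$ until it is over $[1+\alpha,1+\beta)$. Hence every cycle of $\sigma$ meets $P_J$. By Lemma \ref{lem:merge}(3), it is enough to show that $J$ is flexible.

The group $\tilde G=\{(x,t)\in G\times\RR\mid\chi(x)\equiv t\}$ is generated by $\tilde a=(a,\alpha)$, $\tilde b=(b,\beta)$, $\tilde c=(c,\gamma)$ and $w=(0,1)$. We identify $J$ with the set of its elements with $t\in[0,\delta)$. Define a permutation $\varphi$ of $J$ by $\varphi(y)=y+\tilde b$ if $t(y)<|\alpha|$, and $\varphi(y)=y+\tilde a$ otherwise.

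For $y\in\tilde G$ and $m\in\ZZ$, exactly one point $y+i\tilde a+j\tilde b$ with $i+j=m$ lies in $J$. If $y\in J$, this point is $\varphi^m(y)$. So the cycles of $\varphi$ correspond bijectively to the elements of $\Omega=\tilde G/\langle\tilde a,\tilde b\rangle$. This group is finite and is generated by $\tilde c$ and $w$.

Suppose that the cycle $\omega\in\Omega$ has $p$ steps $\tilde a$ and $q$ steps $\tilde b$. Then $p/q=\beta/|\alpha|\in(\frac12,2)$. Also $(p,q)\ne(1,1)$, since $a+b\ne0$. Hence $p,q\ge2$.

Two of the three points of $\sigma(Z_y)$ belong to $Z_{\varphi(y)}$. Adding $y,\varphi(y),\varphi^2(y),\dotsc$ one at a time, we see from Lemma \ref{lem:merge} that each cycle $\omega$ is flexible. We now follow the third point, for $y\in\omega$.
\begin{itemize}
\item If $\varphi(y)=y+\tilde a$, it is $y+\tilde b+\tilde c$, with $t\in[\gamma+\delta,\gamma+\delta+\beta)$. After some steps $\tilde b$, possibly none, it first reaches $P_J$ at a point $y'+\tilde a+w$ with $y'\in J$. This gives a link from $\omega$ to $\omega+\tilde c-w$.
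\item If $\varphi(y)=y+\tilde b$, it is $y+\tilde a+\tilde c$, with $t\in[\gamma+\alpha,\gamma)$. After some steps $\tilde a$, possibly none, it first reaches $P_J$ at a point $y'+\tilde b$ with $y'\in J$. This gives a link from $\omega$ to $\omega+\tilde c$.
\end{itemize}
Thus $\omega$ has at least two links to each of $\omega+\tilde c-w$ and $\omega+\tilde c$. These two differences generate the finite group $\Omega$. So every nonempty proper union of cycles has two links to one cycle outside it. By Lemma \ref{lem:merge}(2), $J$ is flexible.
\end{proof}

\subsection{Cycles on a torus}
Let $L\subset\ZZ^2$ be a subgroup of finite index $N$. The grid with edge directions $(1,0)$, $(0,1)$, $(1,1)$ is drawn without crossings on the torus $\RR^2/L$. The \emph{class} of a directed cycle in this grid is the sum of its steps, an element of $L$. A vector of $L$ is \emph{primitive} if it lies in $pL$ for no prime $p$. The next lemma is the topological counterpart of the lemmas in \cite[Section 2.2]{DMMMN}; see also \cite{CW}.

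\begin{lemma}\label{lem:torus}
Consider a family of vertex-disjoint directed cycles in this grid, and suppose that some linear form is positive on all their classes. If the sum of the classes is primitive, then the family consists of one cycle.
\end{lemma}

\begin{proof}
The cycles are disjoint non-contractible simple closed curves. So their classes are primitive and equal up to sign \cite[Chapter 2]{Ro}. By positivity they are equal.
\end{proof}

There is a character of $\ZZ^2/L$ with values $\alpha,\beta$ at $(1,0),(0,1)$ if and only if
\begin{equation}\label{eq:dual}
\lambda:=N(\beta,-\alpha)\in L .
\end{equation}
Indeed, $z\in L$ if and only if $\det(z,z')\in N\ZZ$ for all $z'\in L$.

\begin{lemma}\label{lem:primitive}
Let $L_i\subset\ZZ^2$ be subgroups of finite index $N_i$, such that each nonzero vector lies in only finitely many of them. Fix an integer $M\ge1$ and a nonempty open set $O\subset\RR^2$. Let $z_i\in L_i$ lie in $pL_i$ for no prime $p$ dividing $M$. Then, for large $i$, the set $(z_i+ML_i)\cap N_iO$ contains a primitive vector of $L_i$.
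\end{lemma}

\begin{proof}
By Weyl's criterion, the characters of $\ZZ^2/L_i$ become equidistributed in $(\RR/\ZZ)^2$. By \eqref{eq:dual}, the covering radius of $L_i/N_i$ tends to $0$. So this lattice has a reduced basis $e_1,e_2$ whose lengths tend to $0$. Write $z_i/N_i=x_0e_1+y_0e_2$ and $m=\gcd(y_0,M)$.

Fix a disc of radius $2\varepsilon$ in $O$. Consider the real numbers $y$ for which the line $ye_2+\RR e_1$ meets the concentric disc of radius $\varepsilon$. Up to sign, they include an interval $[Y,(1+\kappa)Y]$, where $\kappa>0$ is fixed and $Y\to\infty$. By the prime number theorem for arithmetic progressions, one of them has the form $y=\pm m\ell\equiv y_0\pmod M$ with $\ell>M$ prime. For large $i$, the corresponding line contains two points $xe_1+ye_2$ and $(x+M)e_1+ye_2$ of $O$ with $x\equiv x_0\pmod M$. Both $x$ and $x+M$ are prime to $m$, and one of them is prime to $\ell$.
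\end{proof}

\subsection{Proof of Theorem \ref{thm:three}}
Suppose that no $R_0$ works. Then there is a sequence of non-Hamiltonian digraphs satisfying the hypotheses, in which the $i$th has an $i$-independent pair. We omit the index $i$, take it large, and pass to subsequences freely. So we may assume that the same pair is independent throughout, and that the parities of $a,b,c$ are constant. We may also assume that for each $m\in\ZZ^3$ the relation $m_1a+m_2b+m_3c=0$ either holds for all large $i$ or fails for all large $i$.

The relations that eventually hold form a subgroup of $\ZZ^3$ that meets a coordinate plane only in $0$. Hence this subgroup is $\ZZ\mu$ for some $\mu$, possibly zero. Identify a character with the triple of its values at $a,b,c$. For large $i$ the characters lie in
\[
T=\{x\in(\RR/\ZZ)^3\mid\mu\cdot x=0\}.
\]
By Weyl's criterion they become equidistributed in $T$. So for every $\varepsilon>0$ they are eventually $\varepsilon$-dense in $T$.

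The hypotheses exclude $\mu=(1,0,0)$, $(1,-1,0)$ and $(2,-2,0)$. After renaming the generators and changing the sign of $\mu$, we are in one of three cases.

\medskip\noindent\textbf{Case I:} \emph{$\mu=0$, or $\mu=(2,2,0)$, or $\mu_3\ge3$, or $\mu_3=2$ with $\mu_1,\mu_2$ not both even.}

Here $a+b\ne0$. Fix an odd generator $o\in\{a,b,c\}$. For an admissible triple $t=(\alpha,\beta,\gamma)$ put
\[
t^a=t-(0,0,1),\qquad t^b=t,\qquad t^c=t+(1,0,0).
\]
In $t^o$ the coordinate belonging to $o$ is the middle one. The points $\frac12\bigl(t^o+(e,e,e)\bigr)$, with $t$ admissible and $e\in\{0,1\}$, form an open set $U\subset(\RR/\ZZ)^3$. If a character $\psi$ lies in $U$, then $\sigma_{2\psi}$ has an odd number of cycles by Lemma \ref{lem:sign}(1), and Proposition \ref{prop:band} gives a contradiction. So it is enough to show that $U$ meets $T$, that is, to solve
\begin{equation}\label{eq:parity}
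\mu\cdot t^o+e(\mu_1+\mu_2+\mu_3)\in2\ZZ .
\end{equation}

If $\mu=0$ or $\mu=(2,2,0)$, take $t=(-\eta,\eta,\frac12)$ with $\eta>0$ small. Otherwise, for each integer $j$ with $1\le j\le\mu_3-1$, there is an admissible triple $t=(-\eta,\eta,\gamma)$ with $\mu\cdot t=j$, since $\gamma$ is close to $j/\mu_3$. If $\mu_3\ge3$, one of $j=1,2$ solves \eqref{eq:parity}. If $\mu_3=2$ and $\mu_1+\mu_2$ is odd, one of $e=0,1$ does. If $\mu_3=2$ and $\mu_1,\mu_2$ and the generator $c$ are odd, take $o=c$ and $j=1$.

There remains the situation in which $\mu_3=2$, the numbers $\mu_1,\mu_2$ are odd, and $c$ is even. Then $n$ is even, and the relation $\mu$ shows that $a$ and $b$ have the same parity. So both are odd. As $\mu$ is primitive, $T=2T$, and the doubles of characters become $\varepsilon$-dense in $T$. The same is then true of their coset $\{\chi\mid\chi(n/2)\ne0\}$. Since $T$ contains an admissible triple, Lemma \ref{lem:sign}(2) and Proposition \ref{prop:band} give a contradiction.

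\medskip\noindent\textbf{Case II:} \emph{$\mu=\nu$ is one of $(1,1,-1)$, $(1,1,1)$, $(1,0,1)$, or $\mu=2\nu$ with $\nu$ one of the first two.}

Let $G'=G$ if $\mu=\nu$, and $G'=G/\langle n/2\rangle$ otherwise. Put $N=|G'|$. The relations that eventually hold in $G'$ are the multiples of $\nu$. So $G'=\ZZ^2/L$, where $a$ and $b$ are the images of $\bar a=(1,0)$ and $\bar b=(0,1)$, and the lattices $L$ satisfy the hypothesis of Lemma \ref{lem:primitive}. The generator $c$ is the image of $\bar c=(1,1)$, $(-1,-1)$ or $(-1,0)$ respectively. Thus the digraph of $G'$ lies in the grid on $\RR^2/L$. For a generator $s$ and a prime $p$, we have $N\bar s\in pL$ exactly when $p$ divides $\gcd(s,N)$.

Let $\chi$ be a character of $G'$, and let $z=A\bar a+B\bar b+C\bar c$ be the sum of the classes of the cycles of $\sigma_\chi$. We use the following ranges of $\alpha<\beta<\gamma$, and compute $z$ from \eqref{eq:counts} and \eqref{eq:dual}:
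\[
\begin{array}{c|c|c|c}
\nu&\gamma&\text{range}&z\\ \hline
(1,1,-1)&\alpha+\beta&0<\alpha<\beta<1&N\bar b+\lambda\\
(1,1,1)&1-\alpha-\beta&\alpha,\beta,\gamma\text{ within }1/50\text{ of }1/3&N\bar a-3\lambda\\
(1,0,1)&1-\alpha&\alpha,\beta,\gamma\text{ within }1/50\text{ of }1/2&N\bar a-2\lambda
\end{array}
\]
In each row, $z$ runs over all vectors of a coset of $L$, $3L$ or $2L$ that lie in $NO$, for a fixed nonempty open set $O$.

In each row some linear form is positive on all cycles. In the first, take the sum of the coordinates. In the other two, every step by $a$ or $c$ is followed by a step by $b$. So we may take the forms with values $(-1,2,-1)$ and $(0,1,0)$ at $(\bar a,\bar b,\bar c)$. By Lemma \ref{lem:torus}, $\sigma_\chi$ is a Hamiltonian cycle of $G'$ whenever $z$ is primitive.

Consider the first two rows, and let $o$ be a generator that is odd in $G$. In the second row, name the generators so that $3\nmid\gcd(a,N)$. Lemma \ref{lem:primitive}, with $M=2$ or $M=6$, provides a primitive $z$ with $z\equiv N\bar o\pmod{2L}$. This is a contradiction if $G'=G$. If $G'\ne G$, let $e_o$ be the unit vector of $\ZZ^3$ belonging to $o$. Then
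\[
(A,B,C)-Ne_o=2m+j\nu
\]
for some relation $m$ of $G'$ and some integer $j$. The coordinates of the left side have sum $0$, and those of $\nu$ have odd sum, so $j$ is even. The right side is therefore twice a relation of $G'$, and hence a relation of $G$. So $Aa+Bb+Cc=No=n/2$ in $G$. Going twice around our cycle gives a Hamiltonian cycle of $G$, a contradiction.

In the third row $G'=G$. If $a$ is odd, Lemma \ref{lem:primitive} applies with $M=2$. Otherwise $c=-a$ is also even, and $b$ is odd. Since $\beta-\alpha<1/25$ is a positive value of $\chi$, there is $g$ with $\chi(g)$ within $1/25$ of $1/4$. The permutation $\pi'=\tau_g\pi\tau_g^{-1}$ has its support over a small arc near $3/4$, disjoint from the support of $\pi$. So $\tau_b\pi\pi'$ is a cover, and again every step by $a$ or $c$ is followed by a step by $b$. The sum of its classes is $2N\bar a-N\bar b-4\lambda$, which is not in $2L$. Lemma \ref{lem:primitive} with $M=4$ and Lemma \ref{lem:torus} give a Hamiltonian cycle.

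\medskip\noindent\textbf{Case III:} \emph{$\mu=(0,0,2)$.}

Now $c=n/2$. Write $G'=G/\langle c\rangle=\ZZ^2/L$ as before, with $N=n/2$. Lemma \ref{lem:primitive} again applies to $L$. The formula $f(p,q)=p(a+c)+q(b+c)$ defines a homomorphism $L\to\{0,c\}$. Some nonzero class of $L/2L$ has $f=(N+1)c$. For odd $N$ this is clear. For even $N$, one of $a,b$ is odd, so $f(N,0)=c$ or $f(0,N)=c$. Hence there is a primitive $(p,q)\in L$ such that, with $u=N-p-q$,
\[
0<u<\min(p,q)\qquad\text{and}\qquad pa+qb+uc=c .
\]

Let $\chi$ be the character of $G'$ with $\chi(a)=q/N$ and $\chi(b)=-p/N$. Let $x\in G'$ travel by $a$ if $N\chi(x)\in[0,p)$, and by $b$ if $N\chi(x)\in[p,p+q)$. This defines disjoint cycles whose classes have sum $(p,q)$. By Lemma \ref{lem:torus} there is only one, say $Z$.

Each of the $u$ vertices $x$ missed by $Z$ has $N\chi(x)\in[-u,0)$. So $Z$ contains the path $x-b\to x-b+a\to x+a$, which can be replaced by $x-b\to x\to x+a$. The $u$ paths of the first kind are arc-disjoint.

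Walk twice around $Z$ in $G$. In the first round, insert a step by $c$ at each vertex $x-b+a$. In the second, use the replacements and insert a step by $c$ at each $x$. Each round has total displacement $pa+qb+uc=c$. So the two rounds pass through different preimages of every vertex of $G'$ that they share. The walk is a Hamiltonian cycle. This contradiction completes the proof. \qed

\section{On arbitrary connection sets}\label{sec:general}

To reduce the general case to Theorem \ref{thm:three}, we need the following statement. It was conjectured by Curran and Witte \cite{CW}; see \cite[Conjecture 1.5]{LW}.

\begin{proposition}\label{prop:minimal}
If $S$ is a minimal generating set of $G$ with $r\ge3$ elements, then $\Cay(G;S)$ is Hamiltonian.
\end{proposition}

\begin{proof}
\textbf{Step 1: choice of two generators.} The indices $k_s=[G:\langle S\setminus\{s\}\rangle]$ exceed $1$ and are pairwise coprime. If some generator other than $s$ is odd, then $k_s$ is an odd number. Let $c_1$ be an odd generator of least index. Among the other generators, let $x$ and $y$ have the largest and the second largest index. Then $k_x\ge2r-1$ and $k_y\ge2r-3$.

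Put $(a,b)=(y,x)$, unless $x$ is even and $y$ is odd. In that case put $(a,b)=(x,y)$. All $r$ indices are then odd and $k_{c_1}<k_y$, so $k_y\ge2r-1$. In both cases
\[
k_b\ge2r-1,\qquad k_a\ge2r-3,\qquad\text{and $b$ is odd if $a$ is odd.}
\]
Write $S\setminus\{a,b\}=\{c_1,\dotsc,c_{r-2}\}$, $K_0=0$, $K_i=\langle c_1,\dotsc,c_i\rangle$ and $K=K_{r-2}$. Since $c_1$ is odd, $Q=G/K$ and $K/K_1$ have odd order. The order $\ell$ of $a$ in $Q$ is an odd multiple of $k_a$. The group $Q$ consists of $h=k_b$ cosets of $\langle a\rangle$, which we call \emph{rows} and index by $j\in\ZZ_h$.

\smallskip
\textbf{Step 2: a cycle in $Q$.} Choose integers $u_j\ge0$ with $u_{j-1}+u_j\le\ell-1$ for all $j$, and let $u=\sum u_j$. Start at $0$. In each row $j$, take $\ell-1-u_j$ steps by $a$, and then one step by $b$ to the next row. The total displacement is
\[
g=pa+hb,\qquad p=h(\ell-1)-u .
\]
This walk is a cycle of $Q$ exactly when $u$ lies in a certain residue class modulo $\ell$. The class is nonzero, because $k_a$ must divide $p$ and so $u\equiv-h\not\equiv0\pmod{k_a}$.

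We can take $u$ in this class, of either parity, with at least $2r-5$ of the $u_j$ equal to $1$. Indeed, select two pairwise non-adjacent rows if $r=3$, and three if $r\ge4$, and allow $0\le u_j\le\ell-2$ there. Put $u_j=1$ in $2r-5$ other rows, and allow $u_j\in\{0,1\}$ in the rest. For $r=3$ this gives every $u$ from $1$ to $2\ell-1$. For $r\ge4$ we have $\ell\ge5$, and it gives $2\ell$ consecutive values of $u$. As $\ell$ is odd and the class is nonzero, both parities occur in it.

If $n$ is odd, take $u$ even. If $n$ is even, we want $g+u$ to be odd. When $a$ is even, this is a choice of the parity of $u$. When $a$ and $b$ are both odd it is automatic, since $p+h+u=h\ell$.

The cycle misses the $u_j$ vertices of row $j$ that precede its entry point in that row. If $u_j>0$, the cycle reaches this entry point by $u_j$ steps $a$ followed by a step $b$. We call this path the \emph{lower route} of segment $j$. The \emph{upper route} has the same ends, and takes the step $b$ first. Its interior consists of the $u_j$ missed vertices. Since $u_{j-1}+u_j\le\ell-1$, different segments are arc-disjoint.

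\smallskip
\textbf{Step 3: lifting to $G$.} Assign to each segment a generator $c\in S\cap K$ and a set $X\subset K$ such that every coset of $\langle c\rangle$ in $K$ meets both $X$ and its complement. Let $\kappa(x)$ be the first of $x+c,x+2c,\dotsc$ that lies in the same part of $K$ as $x$.

Place a walker at each vertex of $K$, and let all walkers follow the cycle of Step 2. Suppose that they begin a segment at the vertices $v+x$, $x\in K$, where $v$ is the sum of the steps of that cycle so far. Those with $x\in X$ take the upper route, and the others take the lower route. In each coset of $K$ interior to its route, a walker moves by $c$ until the next such step would reach a vertex at which a walker entered that coset. It then takes the next step of its route.

Every vertex of each interior coset is visited once. The walker from $v+x$ ends the segment at $v+u_ja+b+D_j(x)$, where
\[
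D_j=(\tau_{-c}\kappa)^{\,}\text{ if }u_j=1,\qquad\text{and in general}\qquad D_j=\tau_{-c}^{u_j}\kappa^{u_j}.
\]
So the walkers again fill a coset of $K$. We obtain a cover of $\Cay(G;S)$ all of whose cycles meet $K$. Its first-return map on $K$ is $\Pi=\tau_gD_h\dotsm D_1$, where $D_j$ is the identity if $u_j=0$.

In each coset of $\langle c\rangle$, the permutation $\kappa$ has two cycles and $\tau_c$ has one. So $D_j$ has sign $(-1)^{u_j[K:\langle c\rangle]}$. Suppose that $u_j=1$, and call $x$ an \emph{end} if $x$ and $x+c$ lie in different parts. Then $D_j$ permutes cyclically the ends in each coset of $\langle c\rangle$, and fixes all other points. Every nonempty subset of even size of a coset is its set of ends for some $X$.

\smallskip
\textbf{Step 4: signs.} For each $i\ge2$, assign $c_i$ to two segments with $u_j=1$. Assign $c_1$ to all other segments. At least one of these has $u_j=1$. For a segment with generator $c_i$, take $X$ to be a union of cosets of $K_{i-1}$. This is possible because $c_i\notin K_{i-1}$. Then $D_j$ acts trivially on $K/K_m$ for $m\ge i$. For $m<i$ it induces on $K/K_m$ the permutation defined in the same way by $X/K_m$.

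We claim that, for any such choices, $\Pi$ has an odd number of cycles on each $K/K_m$. For each $i\ge2$, the signs of the two segments with generator $c_i$ cancel. If $m\ge1$, then $K/K_m$ has odd order, $\tau_g$ is an even permutation of it, and the claim follows. On $K$ itself, $\Pi$ has the sign of $\tau_g$ times $(-1)^u$, because $[K:K_1]$ is odd. Since $[G:K]$ is odd, the choice of $u$ in Step 2 makes this sign $(-1)^{|K|-1}$, as required.

\smallskip
\textbf{Step 5: merging.} Suppose that $\Pi$ has one cycle on $K/K_i$, which is true for $i=r-2$. We make it have one cycle on $K/K_{i-1}$. Take a segment with generator $c_i$ and $u_j=1$. We change its set $X$ only inside $Y=K_i/K_{i-1}$, which does not affect the action on $K/K_i$.

On $K/K_{i-1}$ the map $\Pi$ is conjugate to $\Pi'\zeta$, where $\zeta$ is the cyclic permutation of the ends in $Y$, and $\Pi'$ does not depend on these ends. As $\zeta$ is an odd permutation, $\Pi'$ has an even number of cycles by Step 4. Each of them meets $Y$, because $\Pi'$ has one cycle on $K/K_i$. Choose as ends one point of $Y$ from each cycle of $\Pi'$. Then $\Pi'\zeta$ has one cycle. Descending to $i=1$, we obtain a Hamiltonian cycle.
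\end{proof}

\begin{theorem}\label{thm:general}
Let $R=4R_0^2$, and let $S\subset G\setminus\{0\}$ be a generating set with $|S|\ge3$ that contains an $R$-independent pair. Then $\Cay(G;S)$ is Hamiltonian, unless $S=\{a,b,b+n/2\}$ and the conditions of Theorem \ref{thm:known}(2) hold.
\end{theorem}

\begin{proof}
By Proposition \ref{prop:minimal}, we may assume that $S$ contains a minimal generating set $\{a,b\}$ with two elements. We have $2a\ne2b$, since otherwise $a$ or $b$ would generate $G$. Also $n>R$, so we may assume that $a$ has order at least $\sqrt n>2R_0$.

Some $s\in S$ is $2R_0$-independent of $a$. Otherwise each $s\in S$ satisfies a relation $p_ss=q_sa$ with $1\le p_s\le2R_0$ and $|q_s|\le2R_0$. Eliminating $a$ from two such relations shows that no pair in $S$ is $R$-independent.

If $a$ and $b$ are not $R_0$-independent, then $2s\notin\{2a,2b\}$, and Theorem \ref{thm:three} applies to $a,b,s$. If they are $R_0$-independent, it applies to $a,b,c$ for any $c\in S$ with $2c\notin\{2a,2b\}$. If there is no such $c$, then $S\subset\{a,b,a+n/2,b+n/2\}$. For $|S|=3$ we use Theorem \ref{thm:known}(2). For $|S|=4$, an Euler circuit of $\Cay(\ZZ_{n/2};a,b)$ lifts to a Hamiltonian cycle, as noted in \cite[Section 5]{LW}.
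\end{proof}

The connection sets not covered by this theorem are very restricted. Put $M=R!$ and $W=M^2R$.

\begin{lemma}\label{lem:narrow}
If a generating set $S$ has no $R$-independent pair, then there is an integer $v$ with $\gcd(v,n)\le W$ such that every $vs$, $s\in S$, is congruent modulo $n$ to an integer in $[-W,W]$. It can be computed in time polynomial in $|S|$ and $\log n$.
\end{lemma}

\begin{proof}
If $n\le M$, take $v=1$. Otherwise some $a\in S$ has order greater than $R$. Each $s\in S$ then satisfies $ps=qa$ with $1\le p\le R$ and $|q|\le R$. Hence $Ms=q_sa$ with $|q_s|\le MR$. In particular $MG\subset\langle a\rangle$, so $k=\gcd(a,n)$ divides $M$. Solve $v_0a\equiv k\pmod n$ and put $v=Mv_0$. Then $\gcd(v,n)\le Mk$ and $vs\equiv q_sk$.
\end{proof}

\begin{corollary}\label{cor:bounded}
Every connected circulant digraph of outdegree greater than $W(2W+1)$ is Hamiltonian. Apart from those in Theorem \ref{thm:known}(2), the number of isomorphism classes of connected non-Hamiltonian circulant digraphs of order $n$ and outdegree at least three is bounded independently of $n$.
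\end{corollary}

\begin{proof}
For such a non-Hamiltonian digraph, Theorem \ref{thm:general} and Lemma \ref{lem:narrow} provide $v$. After multiplying $S$ by a unit, we may assume that $v$ divides $n$ and $v\le W$. Then $S$ lies in a set of at most $W(2W+1)$ elements that depends only on $n$ and $v$.
\end{proof}

\section{Computational complexity}\label{sec:complexity}

\begin{theorem}\label{thm:P}
There is a deterministic algorithm that, given $n$ and $S$ in binary, decides in polynomial time whether $\Cay(\ZZ_n;S)$ is Hamiltonian.
\end{theorem}

\begin{proof}
We first check that $S$ generates $\ZZ_n$. The case $|S|=1$ is then trivial.

The case $S=\{a,b\}$ is known \cite{YBCW}, and we recall an argument. Let $m=\gcd(a-b,n)$. Theorem \ref{thm:known}(1) asks for $i\in[0,m]$ such that $b+i(a-b)/m$ is prime to $n/m$. As $(a-b)/m$ is prime to $n/m$, Iwaniec's bound for the Jacobsthal function \cite{I} shows that the least such $i\ge0$ is $O(\log^2n)$. So we can find it by trial.

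Let $|S|\ge3$. A bounded number of tests for each pair decides whether $S$ has an $R$-independent pair. If it has one, Theorem \ref{thm:general} gives the answer. If not, we compute $v$ as in Lemma \ref{lem:narrow}.

Let $f=\gcd(v,n)\le W$ and $d=n/f$. Let $F$ be the subgroup of order $f$, which is the kernel of multiplication by $v$, and solve $vg\equiv f\pmod n$. Every vertex is uniquely $jg+x$ with $0\le j<d$ and $x\in F$. Every generator is $j_sg+x_s$ with $|j_s|\le W$ and $x_s\in F$. So our digraph arises from a Cayley digraph on $\ZZ\times F$ by identifying $(j+d,x)$ with $(j,x+x_0)$, where $x_0=dg\in F$. Up to isomorphism, only finitely many digraphs on $\ZZ\times F$ occur. If $d\le2W$ we use exhaustive search.

For $m\ge W$, consider the strip $[0,m)\times F$. The arcs that enter or leave it form a bounded set, which can be labelled independently of $m$. A system of disjoint paths that cross the strip and together cover it matches some entering arcs with some leaving arcs. Call the set of all matchings obtained in this way the \emph{profile} of length $m$. It is an object of bounded size.

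The profile of length $m+m'$ is determined by those of lengths $m$ and $m'$. To obtain it, glue all pairs of matchings that use the same arcs on the common boundary, and discard the pairs that create a closed cycle. By repeated doubling, we compute the profile of length $d$ with $O(\log n)$ such operations.

A Hamiltonian cycle has an arc that changes the coordinate $j$, so one of its translates crosses the boundary of $[0,d)\times F$. Hence the digraph is Hamiltonian if and only if some matching in the profile of length $d$ closes up to a single cycle when the two ends of the strip are identified by means of $x_0$.
\end{proof}

Applying the algorithm to each threshold, we find in polynomial time the optimal value of the bottleneck travelling salesman problem for any circulant cost matrix. This was known for symmetric matrices \cite{BS} and for two stripes \cite{YBCW}.

\begin{remark}
The constant $R_0$ comes from a compactness argument, and we have not estimated it. The algorithm needs only its existence. We also do not prove that the two families of \cite{LW} are the only connected non-Hamiltonian circulant digraphs of outdegree at least three. Our results confine any further example to the quotients of finitely many Cayley digraphs on groups $\ZZ\times F$. Since there are finitely many profiles, the Hamiltonicity of these quotients is eventually periodic in $d$, for each fixed $x_0$.
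\end{remark}

\end{document}
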